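\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IO}{\mathbb{O}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Dev}{Dev}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

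\title{Einstein deformations of symmetric spaces of type $A_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinite-dimensional families of complete Einstein deformations of the irreducible rank two symmetric spaces $SL(3,\IR)/SO(3)$, $SL(3,\IC)/SU(3)$, $SL(3,\IH)/Sp(3)$ and $E_6^{-26}/F_4$. The data at infinity are smooth projective planes. Every plane near the classical one is filled in by an Einstein metric with almost symmetric curvature, and the metric determines the plane up to duality.

In the real case the metrics are asymptotically symmetric. This solves, for $SL(3,\IR)/SO(3)$, the existence problem posed by Biquard and Mazzeo, who had treated products of two rank one spaces.

The analytic input is Bamler's $L^1$-decay estimate for the heat kernel of the Einstein operator, which was designed to prove rigidity of these spaces.
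\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Einstein deformations of symmetric spaces}
An irreducible symmetric space of noncompact type is Einstein, and one may ask whether it can be deformed through complete Einstein metrics. In rank one, deformations are obtained by changing a geometric structure on the sphere at infinity. Biquard and Mazzeo (\cite{BM1}, \cite{BM2}) proposed to extend this theory to higher rank, with structures on the Furstenberg boundary as data. In this paper we construct such deformations for the four irreducible spaces with root system $A_2$.

Let $\IK$ be $\IR$, $\IC$, $\IH$ or $\IO$, put $d=\dim_\IR\IK$, and let $(X,\ov g)$ be, respectively,
\[ SL(3,\IR)/SO(3),\qquad SL(3,\IC)/SU(3),\qquad SL(3,\IH)/Sp(3),\qquad E_6^{-26}/F_4 . \]
Then $\dim X=2+3d$, and we normalize $\Ric=\lambda\ov g$ with $\lambda=-3d$. The Furstenberg boundary of $X$ is the flag manifold $F\subset P_+\times P_-$ of the classical plane $\IK P^2$. Here $P_+$ is the space of points, $P_-$ is the space of lines, and $F$ consists of the incident pairs. Any submanifold $\Pi\subset P_+\times P_-$ that is $C^\infty$-close to $F$ is again the incidence relation of a projective plane (see subsection \ref{subsec:planes}), and we simply call $\Pi$ a \emph{plane}. An \emph{isomorphism} of planes is a pair of diffeomorphisms of $P_+$ and $P_-$ that takes one incidence relation to the other. The \emph{dual} plane arises by exchanging points and lines.

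Let $\pp$ be the tangent space of $X$ at a basepoint and $\ov R$ its curvature tensor. For a Riemannian manifold $(N,g)$ of the same dimension as $X$ we set
\[ \dev_g(y)=\min\big\{|u^*R_g-\ov R| \;:\; u:\pp\to T_yN \text{ a linear isometry}\big\}. \]

\begin{Theorem}\label{Thm:A}
For every $\varepsilon>0$ there is a $C^\infty$-neighborhood $\UU$ of the classical plane such that to each $\Pi\in\UU$ we can assign a complete Riemannian manifold $(X_\Pi,g_\Pi)$, diffeomorphic to $\IR^{2+3d}$, with the following properties:
\begin{enumerate}[(a)]
\item $\Ric_{g_\Pi}=\lambda g_\Pi$, and $\dev_{g_\Pi}<\varepsilon$ everywhere.
\item If $g_\Pi$ and $g_{\Pi'}$ are isometric, then $\Pi$ is isomorphic to $\Pi'$ or to its dual.
\item $g_F=\ov g$, and $g_\Pi$ is not locally symmetric unless $\Pi$ is isomorphic to the classical plane.
\end{enumerate}
\end{Theorem}

For $\IK=\IR$, the two fibrations of $\Pi$ form a path geometry, which is the parabolic geometry modelled on $F$. In this case the metrics approach the symmetric one in all directions, including those along the walls of the Weyl chamber.

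\begin{Theorem}\label{Thm:B}
If $X=SL(3,\IR)/SO(3)$, then the metrics in Theorem \ref{Thm:A} can be chosen to be asymptotically symmetric, in the sense that $\dev_{g_\Pi}(y)\to0$ as $y\to\infty$.
\end{Theorem}

These metrics depend on infinitely many parameters, even modulo isometry:

\begin{Corollary}\label{Cor:infdim}
Let $(\Pi_s)_{s\in S}$ be a smooth family of planes in $\UU$, where $S$ is a finite-dimensional manifold with countably many components. Then there are planes $\Pi$, arbitrarily close to $F$, such that $g_\Pi$ is isometric to none of the $g_{\Pi_s}$.
\end{Corollary}

\begin{Corollary}\label{Cor:nogap}
For every $\varepsilon>0$ there are uncountably many pairwise non-isometric, complete, simply connected Einstein manifolds with $\dev<\varepsilon$ that are not locally symmetric.
\end{Corollary}

Einstein deformations of real hyperbolic space were constructed by Graham and Lee (\cite{GL}). LeBrun (\cite{LeB}) deformed quaternionic hyperbolic space, and Biquard (\cite{Biq}) developed the theory for general rank one spaces. In higher rank, the closest earlier result is that of Biquard and Mazzeo (\cite{BM2}), who described the deformations of a product of two rank one spaces. To our knowledge no deformation of an irreducible space of higher rank was known.

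In the opposite direction, Bamler (\cite[Corollary 1.3]{Bam}) showed that an Einstein metric $g$ on $X$ with constant $\lambda$ and $(1-\varepsilon_0)\ov g<g<(1+\varepsilon_0)\ov g$ is isometric to $\ov g$, where $\varepsilon_0=\varepsilon_0(X)>0$. So our non-symmetric metrics are not uniformly close to $\ov g$ under any diffeomorphism. The same happens for the quaternionic deformations of LeBrun and Biquard. Corollary \ref{Cor:nogap} shows that closeness of the metrics cannot be replaced by closeness of the curvature tensors in Bamler's result.

We do not classify all deformations, and we leave the following questions open.

\begin{Question}
Does every complete, simply connected Einstein manifold with sufficiently small $\dev$ come from a (possibly non-smooth) projective plane? Is it determined by that plane?
\end{Question}

\begin{Question}
Which irreducible spaces of type $B_2$, $BC_2$ or $G_2$ have Einstein deformations?
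\end{Question}

\subsection{Almost symmetric metrics}
The approach of \cite{BM2} requires an analysis of the Einstein operator at the corner of a compactification. Here we avoid this by using the main idea of \cite{Bam}: the heat kernel of the Einstein operator on $X$ decays exponentially in $L^1$. This makes the operator invertible on bounded tensors, without any weight. The estimate survives on manifolds that resemble $X$ only locally. Put
\[ \Dev_g=\dev_g+\sum_{j=1}^5|\nabla^jR_g| . \]

\begin{Proposition}\label{Prop:Einstein}
There are $\varepsilon_1>0$ and $C<\infty$ such that the following holds. If $(N,\hat g)$ is complete and $\Dev_{\hat g}\le\varepsilon\le\varepsilon_1$, then there is a smooth metric $g$ with
\[ \Ric_g=\lambda g \qquad\text{and}\qquad \Vert g-\hat g\Vert_{C^{2,1/2}}\le C\varepsilon . \]
If $\Dev_{\hat g}\to0$ at infinity, then $g-\hat g$ and its first two derivatives tend to zero at infinity. If $\hat g=\ov g$, then $g=\ov g$.
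\end{Proposition}

For related perturbation results under other hypotheses, see Min-Oo and Ruh (\cite{MR}) and Hamenst\"adt and J\"ackel (\cite{HJ}). Proposition \ref{Prop:Einstein} reduces our problem to two geometric ones: to build a metric with small $\Dev$ from a plane, and to recover the plane from the metric.

\subsection{Outline of the paper}
In polar coordinates, $X$ is a family of copies of $F$ over a Weyl chamber. The metric stretches three subbundles of $TF$ at different exponential rates. Two of them are tangent to the fibers of $F\to P_\pm$, and these fibers collapse over the two walls. We will replace the two fibrations by those of $\Pi$. The resulting metric is far from $\ov g$. However, all exponentially growing terms in its curvature vanish because the two subbundles are still integrable.

Section \ref{sec:analysis} contains the proof of Proposition \ref{Prop:Einstein}. In section \ref{sec:geometry} we collect the facts about $X$ and about planes that we need. The almost symmetric metrics are constructed in section \ref{sec:construction}. In section \ref{sec:boundary} we show that isometries induce isomorphisms of planes. The main theorems are deduced in section \ref{sec:proofs}.

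\section{Analytical preliminaries}\label{sec:analysis}
\subsection{The linear estimate}
The Einstein operator on symmetric $2$-tensors is $L=\nabla^*\nabla-2\Rm$, where the curvature acts with the sign for which $\Rm(g)=\Ric$. We quote the following result.

\begin{Theorem}[{\cite[Theorem 4.3 and Proposition 5.1]{Bam}}]\label{Thm:Bamler}
On an Einstein symmetric space of noncompact type without real or complex hyperbolic factors, the heat kernel $k_t$ of $\partial_t+L$ satisfies $\Vert k_t\Vert_{L^1}\le Ce^{-\kappa t}$ for some $\kappa>0$ and all $t>0$.
\end{Theorem}

It follows that, on $X$,
\begin{equation}\label{eq:Liouville}
(L+s)h=0,\quad s\ge0,\quad \sup|h|<\infty \qquad\Longrightarrow\qquad h=0 .
\end{equation}
Indeed, $e^{st}h$ solves the heat equation and is bounded on compact time intervals. So it equals $k_t*h$, which tends to zero uniformly.

Suppose that $(N_i,g_i)$ are complete, that $y_i\in N_i$, and that $\Dev_{g_i}\to0$ uniformly on $B(y_i,r)$ for every $r$. Let $u_i$ realize $\dev_{g_i}(y_i)$, and identify $X$ with $\pp$ by the exponential map. By the Jacobi equation and its derivatives,
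\begin{equation}\label{eq:limit}
(\exp_{y_i}\circ\, u_i)^*g_i\longrightarrow\ov g\qquad\text{in } C^4_{loc}(X).
\end{equation}
When $\Dev$ is small, we define H\"older norms by pulling tensors back to the unit balls of the tangent spaces and taking the supremum over all points. Schauder estimates then hold with uniform constants.

\begin{Lemma}\label{Lem:linear}
If $(N,g)$ is complete and $\sup\Dev_g$ is sufficiently small, then $L:C^{2,1/2}\to C^{0,1/2}$ is invertible, and $\Vert L^{-1}\Vert\le C(X)$.
\end{Lemma}

\begin{proof}
Fix $s_0=s_0(X)$ with $s_0>2|\Rm|+1$ on all such manifolds. Then $L+s_0$ is invertible: solve Dirichlet problems on an exhaustion, and use the maximum principle for $|h|$ and Schauder estimates. By the method of continuity and Schauder estimates, it suffices to prove
\[ \sup|h|\le C\Vert(L+s)h\Vert_{C^{0,1/2}}\qquad\text{for } h\in C^{2,1/2},\quad 0\le s\le s_0 . \]
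If this fails, there are manifolds with $\sup\Dev_{g_i}\to0$, numbers $s_i\in[0,s_0]$ and tensors $h_i$ with $\sup|h_i|=1$ and $(L+s_i)h_i\to0$ in $C^{0,1/2}$. Choose $y_i$ with $|h_i|(y_i)\ge\frac12$ and pull back as in (\ref{eq:limit}). A subsequence converges in $C^2_{loc}$ to a nonzero bounded solution of $(L+s)h=0$ on $X$. This contradicts (\ref{eq:Liouville}).
\end{proof}

\subsection{The nonlinear equation}
\begin{proof}[Proof of Proposition \ref{Prop:Einstein}]
We use the Bianchi gauge, as in \cite{Biq}. Let $\DIV^*$ be the symmetrized covariant derivative on $1$-forms, let $\DIV$ be its adjoint, and put $B=\DIV+\frac12d\tr$. For $g=\hat g+h$ set
\[ \mathcal E(h)=\Ric_g-\lambda g+\DIV_g^*(B_{\hat g}h). \]
Then $\Vert\mathcal E(0)\Vert_{C^{0,1/2}}\le C\varepsilon$, and
\[ D\mathcal E_0(h)=\tfrac12Lh+\tfrac12(\Ric\circ h+h\circ\Ric)-\lambda h . \]
This differs from $\frac12L$ by an operator of norm at most $C\varepsilon$. On a small ball in $C^{2,1/2}$, the remainder $\mathcal Q(h)=\mathcal E(h)-\mathcal E(0)-D\mathcal E_0(h)$ satisfies
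\[ \Vert\mathcal Q(h)-\mathcal Q(h')\Vert_{C^{0,1/2}}\le C\big(\Vert h\Vert_{C^{2,1/2}}+\Vert h'\Vert_{C^{2,1/2}}\big)\Vert h-h'\Vert_{C^{2,1/2}}. \]
By Lemma \ref{Lem:linear} and the contraction principle, there is an $r_0=r_0(X)>0$ such that for small $\varepsilon$ the equation $\mathcal E(h)=0$ has exactly one solution of norm at most $r_0$. This solution has norm at most $C\varepsilon$, and it is smooth by elliptic regularity. If $\hat g=\ov g$, it is zero.

Apply $B_g$ to the equation. For the bounded form $\omega=B_{\hat g}h$ we obtain $\nabla^*\nabla\omega=\Ric_g(\omega)$. Since $\Ric_g\le-g$ for small $\varepsilon$, we get $\frac12\triangle|\omega|^2\ge|\omega|^2$. The Omori--Yau maximum principle gives $\omega=0$, so $g$ is Einstein.

Finally, assume that $\Dev_{\hat g}\to0$ at infinity, and let $y_i\to\infty$. By (\ref{eq:limit}), the pullbacks of $h$ subconverge in $C^2_{loc}$ to a solution of $\mathcal E=0$ on $(X,\ov g)$ of norm at most $r_0$. This limit vanishes by uniqueness.
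\end{proof}

\section{The geometry of symmetric spaces of type $A_2$}\label{sec:geometry}
\subsection{The Jordan algebra model}
We refer to \cite{FK} for the facts in this subsection. Let $V$ be the Jordan algebra of Hermitian $3\times3$ matrices over $\IK$, with inner product $\langle v,w\rangle=\tr(v\circ w)$. Let $K$ be the identity component of $\Aut(V)$. Every element of $V$ has the form $\sum v_ic_i$, where $v_i\in\IR$ and $(c_1,c_2,c_3)$ is a \emph{Jordan frame}, i.e.\ a triple of orthogonal primitive idempotents. The group $K$ acts transitively on Jordan frames.

The space $X$ is the set of positive definite $Q\in V$ with $\det Q=1$, and $\pp$ is the traceless part of $V$. Write $U_w$ for the quadratic representation, so that $U_wv=wvw$ if $\IK$ is associative. The geodesics through $Q$ are
\begin{equation}\label{eq:geodesic}
t\longmapsto U_{Q^{1/2}}\,e^{2tv},\qquad v\in\pp .
\end{equation}
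Taking the initial velocity defines a linear isometry $u_Q:\pp\to T_QX$. The cubic form $\tr v^3$ on $\pp$ extends, via the maps $u_Q$, to a parallel cubic form $\ov\Theta$ on $X$.

\begin{Lemma}\label{Lem:stabilizer}
Every linear isometry of $\pp$ that preserves $\ov R$ lies in $\Aut(V)\cup-\Aut(V)$.
\end{Lemma}

\begin{proof}
Such a map normalizes the holonomy group $K$. A $K$-invariant cubic form on $\pp$ is a symmetric polynomial in the eigenvalues, and hence a multiple of $\tr v^3$. So after a change of sign the map preserves $\tr v^3$. Its extension to $V$ fixing $1$ then preserves $\langle v\circ w,z\rangle$, and therefore the product.
\end{proof}

\subsection{Polar coordinates}\label{subsec:polar}
Both $P_+$ and $P_-$ are copies of the manifold of primitive idempotents, and incidence is orthogonality. So $F$ is the manifold of Jordan frames $x=(c_1,c_2,c_3)$, with projections $\pi_+(x)=c_1$ and $\pi_-(x)=c_3$. Let
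\[ \CC=\{a\in\IR^3 : a_1\ge a_2\ge a_3,\ a_1+a_2+a_3=0\} \]
be the Weyl chamber. The positive roots are
\[ \alpha_+=a_1-a_2,\qquad\alpha_-=a_2-a_3,\qquad\alpha_0=\alpha_++\alpha_- . \]
The map $(x,a)\mapsto\sum e^{2a_i}c_i$ identifies $F\times\operatorname{Int}\CC$ with an open dense set $X_{reg}\subset X$. The coordinate $a$ extends to a proper Lipschitz map $X\to\CC$, and $\pi_\pm(x)$ extends smoothly to $\{\alpha_\pm>0\}$.

There is a $K$-invariant splitting $TF=E_+\oplus E_-\oplus E_0$ into bundles of rank $d$, corresponding to the three roots, with
\[ E_+=\ker d\pi_-,\qquad E_-=\ker d\pi_+ . \]
Set $w_\mu=\sinh\alpha_\mu$ for $\mu\in\{+,-,0\}$. For suitable $K$-invariant metrics $g_\mu$ on $E_\mu$ we have
\[ \ov g=|da|^2+w_+^2g_++w_-^2g_-+w_0^2g_0 . \]
We fix finitely many local frames $(e_i)$ covering $F$, each consisting of orthonormal frames of the three summands. If $e_i\in E_\mu$, we write $\alpha_i=\alpha_\mu$ and $w_i=w_\mu$. Let $\partial_1,\partial_2$ be orthonormal constant vector fields on $\CC$. Then
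\begin{equation}\label{eq:frame}
\partial_1,\quad\partial_2,\quad e_i/w_i
\end{equation}
is an orthonormal frame for $\ov g$. Its image under $u_Q^{-1}$ depends only on $x$, and $u_Q^{-1}(\partial_H)=\sum H_ic_i$ for the constant field $\partial_H$ on $\CC$ with value $H$. In particular, the components of $\ov\Theta$ in this frame depend only on $x$.

\subsection{Two convex functions}
Define
\[ b_\pm(Q)=\tfrac12\log\tr Q^{\pm1},\qquad S_\pm=Q^{\pm1}/\tr Q^{\pm1} . \]
The functions $b_\pm$ are smooth and depend only on $a$. Along the geodesic (\ref{eq:geodesic}) they equal $\frac12\log\langle Q^{\pm1},e^{\pm2tv}\rangle$. Hence, with $u=u_Q$,
\begin{equation}\label{eq:hessian}
db_\pm(uv)=\pm\langle S_\pm,v\rangle,\qquad\nabla^2b_\pm(uv,uv)=2\langle S_\pm,v^2\rangle-2\langle S_\pm,v\rangle^2 .
\end{equation}
Both $b_+-a_1$ and $b_-+a_3$ lie in $[0,\frac12\log3]$. Therefore
\begin{equation}\label{eq:bbounds}
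0\le b_\mp\le2b_\pm+1,\qquad-\tfrac12\log3\le2b_\pm-b_\mp-\alpha_\pm\le\log3 .
\end{equation}
Corresponding eigenvalues $s_\pm\in(0,1)$ of $S_\pm$ satisfy $s_+s_-=(\tr Q\tr Q^{-1})^{-1}\le\frac19$. So $s_++s_-\le1+s_+s_-\le\frac{10}9$, and thus
\begin{equation}\label{eq:tenninths}
\langle S_++S_-,c\rangle\le\tfrac{10}9\qquad\text{for every primitive idempotent } c .
\end{equation}

\subsection{Smooth projective planes}\label{subsec:planes}
A projective plane is \emph{smooth} if its point and line spaces are manifolds, and joining distinct points and intersecting distinct lines are smooth operations.

Let $\Pi\subset P_+\times P_-$ be $C^\infty$-close to $F$. Then $\Pi$ is a smooth projective plane (compare \cite{BI}, \cite{McK}). To see this, consider the manifold of pairs of flags that have the same line. Map it to $P_+\times P_+$, and blow up the diagonal on both sides, replacing it by its normal sphere bundle. For the classical plane we obtain a diffeomorphism of compact manifolds with boundary, because the tangent spaces of the lines through a point form a Hopf fibration. This property is stable under small perturbations. The dual argument applies to intersections.

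We will use the following theorem of B\"odi and Kramer (\cite{BK}): \emph{an isomorphism of smooth projective planes that is a homeomorphism is a diffeomorphism.}

Finally, we choose a convenient parametrization. There are diffeomorphisms $\varphi_\pm:\Pi\to F$, close to the inclusion, that commute with the projections to $P_\pm$. For example, send a flag to the nearest point of the corresponding fiber of $\pi_\pm$. With $\varphi=\varphi_-\circ\varphi_+^{-1}$ we have
\begin{equation}\label{eq:Pi}
\Pi=\{(\pi_+(x),\pi_-(\varphi(x))) : x\in F\},
\end{equation}
and $\varphi\to\id$ in $C^\infty$ as $\Pi\to F$. Put
\[ E'_+=\ker d(\pi_-\circ\varphi)=\varphi^*E_+ . \]
Thus $E'_+$ and $E_-$ are tangent to the two fibrations of $\Pi$.

For $\IK=\IR$ we make a special choice. In this case $F$ is the projectivized tangent bundle of $P_+$, and also that of $P_-$. We let $\varphi_+$ send a flag $(p,\ell)$ to the tangent line of the curve $\ell$ at $p$, and we define $\varphi_-$ dually. Each $\varphi_\pm$ takes the sum of the tangent lines of the two fibrations of $\Pi$ to the tautological contact structure $\xi=E_+\oplus E_-$. Hence
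\begin{equation}\label{eq:contact}
\varphi^*\xi=\xi=E'_+\oplus E_-\qquad(\IK=\IR).
\end{equation}

\section{Construction of the almost symmetric metrics}\label{sec:construction}
\subsection{Statement of the result}
\begin{Proposition}\label{Prop:approx}
For every plane $\Pi$ near $F$ there is a complete manifold $(X_\Pi,\hat g)$, diffeomorphic to $X$, such that $\sup\Dev_{\hat g}\to0$ as $\Pi\to F$. If $\IK=\IR$, then in addition $\Dev_{\hat g}\to0$ at infinity for each fixed $\Pi$.
\end{Proposition}

In this section we call a quantity \emph{small} if it tends to zero uniformly as $\Pi\to F$, together with any fixed number of derivatives. Fix a smooth function $\chi:\IR\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\subsection{The manifold}
Let $\varphi_s(x)=\exp_x(s\exp_x^{-1}\varphi(x))$, $0\le s\le1$, be the short isotopy from $\id$ to $\varphi$. Consider the open sets
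\[ U_\pm=\{\alpha_\pm>0\}\cup\{\alpha_0<5\}\subset X . \]
Their intersection is $X_{reg}\cup\{\alpha_0<5\}$. Define a diffeomorphism $\Phi$ of this intersection by
\[ \Phi(x,a)=(\varphi_{\chi(\alpha_0-4)}(x),a)\ \text{ on } X_{reg},\qquad\Phi=\id\ \text{ on }\{\alpha_0<5\}. \]
Let $X_\Pi$ be obtained from disjoint copies of $U_+$ and $U_-$ by identifying each $y\in U_+$ in the domain of $\Phi$ with $\Phi(y)\in U_-$. Polar coordinates on $X_\Pi$ will always refer to the chart $U_+$.

Since $\Phi$ preserves $a$, we obtain a continuous proper map $a:X_\Pi\to\CC$ and smooth functions $b_\pm$ on $X_\Pi$. A point of $U_+$ and a point of $U_-$ that both lie outside the overlap have different values of $a$, so $X_\Pi$ is Hausdorff. Moreover, the map
\[ (x,a)\longmapsto\big(\varphi_{\chi(\alpha_0-4)\chi(3\alpha_-/\alpha_0)}(x),a\big) \]
agrees with the chart $U_+$ near $\{\alpha_-=0\}$ and with the chart $U_-$ near $\{\alpha_+=0\}$. It therefore extends to a diffeomorphism $X_\Pi\to X$.

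\subsection{The metric away from the walls}
Let $\Omega=\{\alpha_+\ge1,\ \alpha_-\ge1\}$. Choose automorphisms $A=A(x,a)$ of $T_xF$, for $(x,a)\in\Omega$, such that
\begin{equation}\label{eq:A}
A(E_+)=E'_+,\qquad A(E_-)=E_-,\qquad A-\id\ \text{ is small}.
\end{equation}
For $\IK\ne\IR$ we take $A=\id$ on $E_-\oplus E_0$, and on $E_+$ we take the inverse of the orthogonal projection $E'_+\to E_+$. For $\IK=\IR$ the choice is made in subsection \ref{subsec:real}. Set $e'_i=Ae_i$, and let $g'$ be the metric on $\Omega$ for which
\begin{equation}\label{eq:newframe}
\partial_1,\quad\partial_2,\quad f_i=e'_i/w_i
\end{equation}
is orthonormal. It does not depend on the local frame $(e_i)$.

\begin{Lemma}\label{Lem:interior}
The structure functions of the frames (\ref{eq:frame}) and (\ref{eq:newframe}), and their iterated derivatives along the respective frames, are bounded on $\Omega$, and their differences are small. In particular $\Dev_{g'}$ tends to zero uniformly as $\Pi\to F$.
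\end{Lemma}

\begin{proof}
Write $[e'_i,e'_j]=\sum_kc_{ij}^ke'_k$, with the bracket taken at fixed $a$, and $\partial_le'_i=\sum_kt_{li}^ke'_k$. Then
\begin{align}
[f_i,f_j]&=\sum_kc_{ij}^k\,\frac{w_k}{w_iw_j}\,f_k,\label{eq:bracket1}\\
[\partial_l,f_i]&=-(\partial_l\log w_i)f_i+\sum_kt_{li}^k\,\frac{w_k}{w_i}\,f_k .\label{eq:bracket2}
\end{align}
The functions $t_{li}^k$ are small, and the $c_{ij}^k$ differ from their classical values by small amounts. On $\Omega$ the weight $w_i$ is comparable to $e^{\alpha_i}$, and all derivatives of $\log w_i$ of positive order are bounded.

If $\alpha_i+\alpha_j\ge\alpha_0$ on $\CC$, then the factor $w_k/(w_iw_j)$ is bounded. The only other possibility is that $e'_i$ and $e'_j$ both lie in $E'_+$ or both lie in $E_-$. These bundles are integrable, so then $c_{ij}^k=0$ unless $\alpha_k=\alpha_i$. In that case the factor is again bounded.

In (\ref{eq:bracket2}), the factor $w_k/w_i$ is bounded if $\alpha_i=\alpha_0$. Otherwise $e'_i$ lies in $E'_+$ or $E_-$. These bundles do not depend on $a$, so $t_{li}^k=0$ unless $\alpha_k=\alpha_i$.

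Thus all unbounded factors are multiplied by zero, both for $\Pi$ and for $F$. Since $1/w_i$ is bounded, differentiation along the frames preserves these estimates. The components of the curvature tensor and of its covariant derivatives are universal polynomials in the structure functions and their derivatives. This proves the last claim.
\end{proof}

\subsection{The metric near the walls}
Near $\{\alpha_-\le2\}\subset U_+$ we use the metric $\ov g$ of the chart $U_+$. Near $\{\alpha_+\le2\}\subset U_-$ we use the metric $\ov g$ of the chart $U_-$. The two sets meet only in $\{\alpha_0\le4\}$, where the charts agree. So we obtain a locally symmetric metric $g''$ on a neighborhood of their union. Define
\[ \hat g=\rho g'+(1-\rho)g'',\qquad\rho=\chi(\alpha_+)\chi(\alpha_-) . \]
The function $\rho$ is smooth and supported in $\Omega$, and its derivatives are bounded. The interpolation takes place in the two strips
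\[ \Sigma_\pm=\{\alpha_\pm\ge1,\ 1\le\alpha_\mp\le2\}. \]

\begin{Lemma}\label{Lem:strips}
On $\Sigma_\pm$, the matrix that expresses the frame (\ref{eq:newframe}) in terms of the frame (\ref{eq:frame}) of the chart $U_\pm$ differs from the identity by a small amount. In particular $g'-g''$ is small with respect to $g''$.
\end{Lemma}

\begin{proof}
If $e'_i=\sum_kA_i^ke_k$, then on $\Sigma_+$ the nontrivial entries of this matrix are $A_i^kw_k/w_i$. There $w_-$ is comparable to $1$, and $w_+$ and $w_0$ are comparable to each other and bounded below. So $w_k/w_i$ is bounded unless $e_i\in E_-$ and $e_k\notin E_-$. In that case $A_i^k=0$ by (\ref{eq:A}).

On $\Sigma_-\cap\{\alpha_0\ge6\}$ we have $\Phi=\varphi\times\id$. The same argument applies with $\varphi^*e_i$ in place of $e_i$, because $A(E_+)=\varphi^*E_+$. The remaining part of $\Sigma_-$ is compact, and there $\Phi$ is close to the identity.
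\end{proof}

Lemmas \ref{Lem:interior} and \ref{Lem:strips} show that $\sup\Dev_{\hat g}\to0$ as $\Pi\to F$. The map $a$ is proper and Lipschitz for $\hat g$, so $\hat g$ is complete. For $\Pi=F$ we obtain $\hat g=\ov g$. This proves the first part of Proposition \ref{Prop:approx}.

\subsection{The real case}\label{subsec:real}
Let $\IK=\IR$. We use the local frames $(e_+,e_-,e_0)$ that come from left-invariant vector fields on the finite cover $SO(3)\to F$. They are defined up to signs, and $[e_+,e_-]=ce_0$ for a constant $c\ne0$. By (\ref{eq:contact}) there are unique functions $\hat k$ and $\check k$ such that the frames
\begin{align*}
(\hat e_+,\hat e_-,\hat e_0)&=(e_++\hat ke_-,\ e_-,\ e_0),\\
(\check e_+,\check e_-,\check e_0)&=(\varphi^*e_+,\ \varphi^*e_-+\check k\varphi^*e_+,\ \varphi^*e_0)
\end{align*}
have their first vector in $E'_+$ and their second in $E_-$. We can write
\[ \check e_\pm=r_\pm\hat e_\pm,\qquad\check e_0=r_0(\hat e_0+z),\qquad z\in\xi, \]
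where $r_\mu-1$ and $z$ are small. Both frames satisfy the relation $[e_+,e_-]\equiv ce_0$ modulo $\xi$. Hence $r_0=r_+r_-$. With $s=\chi(3\alpha_-/\alpha_0)$, define $A$ by
\[ e'_\pm=r_\pm^s\,\hat e_\pm,\qquad e'_0=r_0^s\,(\hat e_0+sz) . \]
Then (\ref{eq:A}) holds, and $[e'_+,e'_-]\equiv ce'_0$ modulo $\xi$ for each fixed $a$. We now show that $\Dev_{\hat g}\to0$ as $\alpha_0\to\infty$.

Suppose first that $\alpha_-\le\frac13\alpha_0$. Then $s=0$, the $t_{li}^k$ vanish, and $\alpha_+\to\infty$. The factor $w_k/(w_iw_j)$ in (\ref{eq:bracket1}) is $O(e^{-\alpha_+})$, except for the coefficients that describe $[\hat e_-,\hat e_+]$ and $[\hat e_-,\hat e_0]$ modulo $E_-$. These coefficients have exactly their classical values, because $\hat e_-=e_-$ and $\hat e_\mu\equiv e_\mu$ modulo $E_-$. On $\Sigma_+$, the matrix in Lemma \ref{Lem:strips} differs from the identity only in the entry $\hat kw_-/w_+=O(e^{-\alpha_+})$.

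The region $\alpha_-\ge\frac23\alpha_0$ is treated in the same way, with the frame $\varphi^*e_\mu$ in place of $e_\mu$.

In the remaining region both $\alpha_+$ and $\alpha_-$ are at least $\frac13\alpha_0$. The only factor in (\ref{eq:bracket1}) that does not decay is $w_0/(w_+w_-)$. Its coefficient is exactly $c$. The terms $t_{li}^k$ contain a derivative of $s$ and are $O(\alpha_0^{-1})$.

In each case the same bounds hold for derivatives along the frame. This completes the proof of Proposition \ref{Prop:approx}.

\section{Analysis of the boundary at infinity}\label{sec:boundary}
\subsection{Statement of the result}
Let $g_\Pi$ be the Einstein metric that Proposition \ref{Prop:Einstein} associates to $(X_\Pi,\hat g)$. Our aim is the following statement.

\begin{Proposition}\label{Prop:boundary}
If $\Pi$ and $\Pi'$ are sufficiently close to $F$, then every isometry $f:(X_\Pi,g_\Pi)\to(X_{\Pi'},g_{\Pi'})$ induces a homeomorphic isomorphism from $\Pi$ to $\Pi'$ or to its dual.
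\end{Proposition}

The idea of extending a map to the incidence geometry at infinity goes back to Mostow (\cite{Mos}), and the stability of almost straight paths is familiar from Kapovich, Leeb and Porti (\cite{KLP}). We have no sign condition on the curvature, so we give a direct argument based on (\ref{eq:hessian}).

In this section $o(1)$ denotes errors that tend to zero uniformly as the planes tend to $F$. We assume that they are smaller than the finitely many absolute constants that occur. All statements have a $+$ and a $-$ version. The two are exchanged by $Q\mapsto Q^{-1}$ and $v\mapsto-v$, and we usually prove only the first.

\subsection{Model frames}
Put
\[ H_+=(2,-1,-1),\qquad H_-=(1,1,-2),\qquad H_0=(1,0,-1) . \]
On $\{\alpha_\pm>6\}\subset X_\Pi$, the chart $U_\pm$ and the map $\pi_\pm$ define a submersion $\pr_\pm$ onto $P_\pm$. By (\ref{eq:Pi}),
\begin{equation}\label{eq:incidence}
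(\pr_+(y),\pr_-(y))\in\Pi\qquad\text{if }\alpha_+(y)>6\text{ and }\alpha_-(y)>6 .
\end{equation}
The kernel of $d\pi_+$ is $E_-$, and the other two summands are stretched by at least a constant times $e^{\alpha_+}$. Together with the dual statement, this gives
\begin{equation}\label{eq:Lipschitz}
|d\pr_\pm|\le Ce^{-\alpha_\pm} .
\end{equation}
The vector field $\partial_{H_\pm}$ extends smoothly to $\{\alpha_\pm>6\}$ and is tangent to the fibers of $\pr_\pm$. On the regular part of $\{\alpha_0>6\}$, the metric $\hat g$ is the sum of $|da|^2$ and a metric on $F$ that depends on $a$. So the flow lines of the fields $\partial_H$ are $\hat g$-geodesics there.

\begin{Lemma}\label{Lem:frames}
There is a continuous cubic form $\Theta$ on $X_\Pi$ with the following property. For each $y\in X_\Pi$ there are a linear isometry $u:\pp\to(T_yX_\Pi,g_\Pi)$ and a Jordan frame $(c_i)$ such that, with $Q=\sum e^{2a_i(y)}c_i$ and up to errors $o(1)$:
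\begin{enumerate}[(i)]
\item $u^*R=\ov R$ and $u^*\Theta=\tr v^3$;
\item the identities (\ref{eq:hessian}) hold for $|v|\le3$;
\item if $\alpha_0(y)>6$, then $\partial_H=u(\sum H_ic_i)$ and $\nabla_{\partial_H}\partial_H=0$ for each of the three fields $\partial_{H_\mu}$ that is defined at $y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $g''$ we take the map $u_Q$ and the form $\ov\Theta$ of the respective chart. For $g'$ we transport $u_Q$ and $\ov\Theta$ by matching the frames (\ref{eq:frame}) and (\ref{eq:newframe}) at the same point $(x,a)$. By Lemma \ref{Lem:interior}, the Christoffel symbols and curvature components then agree up to $o(1)$. So do the derivatives of $b_\pm$, since these functions depend only on $a$.

On the strips the two metrics are close, by Lemma \ref{Lem:strips}. The same holds for the two cubic forms, because the components of $\ov\Theta$ in the frame (\ref{eq:frame}) depend only on $x$. We patch the cubic forms using $\rho$. Finally, $g_\Pi-\hat g$ is $o(1)$ in $C^2$, so a correction of size $o(1)$ makes $u$ an isometry for $g_\Pi$.
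\end{proof}

We call $u$ a \emph{model frame}. Let $f$ be an isometry as in Proposition \ref{Prop:boundary}, and let $u$ and $u'$ be model frames at $y$ and $f(y)$. By (i), Lemma \ref{Lem:stabilizer} and compactness of the orthogonal group, $(u')^{-1}\circ df\circ u$ is within $o(1)$ of $\Aut(V)$ or of $-\Aut(V)$. Correspondingly $f^*\Theta'=\pm\Theta+o(1)$, and the sign is constant by continuity.

If the sign is negative, we exchange the labels $+$ and $-$ on $X_{\Pi'}$ and replace $u'$, $\Theta'$, $Q$ by $-u'$, $-\Theta'$, $Q^{-1}$. This replaces $\Pi'$ by its dual and preserves all the properties listed above. So from now on we may assume that
\begin{equation}\label{eq:sign}
(u')^{-1}\circ df\circ u\quad\text{is within $o(1)$ of }\Aut(V).
\end{equation}

\subsection{Rays}
A curve $\gamma:[0,\infty)\to X_\Pi$ is a \emph{ray of type} $\mu\in\{+,-,0\}$ if at all times
\[ \nabla_{\dot\gamma}\dot\gamma=o(1)\qquad\text{and}\qquad\dot\gamma=uv+o(1), \]
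where $u$ is a model frame and $v$ has eigenvalues $H_\mu$. The forward flow lines of $\partial_{H_\mu}$ in $\{\alpha_0>6\}$ are rays of type $\mu$. By (\ref{eq:sign}), so are their images under $f$ or $f^{-1}$. Given a ray, we write $q_\pm=(b_\pm\circ\gamma)'$.

\begin{Lemma}\label{Lem:singular}
Let $\gamma$ be a ray of type $\pm$. Then $q_\pm\ge\frac{19}{10}$ for large $t$, $\alpha_\pm(\gamma(t))\to\infty$, and $\pr_\pm\gamma(t)$ converges to a point $\gamma(\infty)\in P_\pm$. If $q_\pm(0)\ge1$ and $\alpha_\pm(\gamma(0))\ge9$, then
\[ \dist(\pr_\pm\gamma(0),\gamma(\infty))\le Ce^{-\alpha_\pm(\gamma(0))} . \]
\end{Lemma}

\begin{proof}
For type $+$ we have $v^2=v+2$. So (\ref{eq:hessian}) gives
\[ q_+'=2(2-q_+)(q_++1)+o(1) . \]
Since $b_+\ge0$, we have $q_+\ge-\frac12$ at some time. The right hand side has a positive lower bound on $[-\frac12,\frac{19}{10}]$. Hence $q_+\ge\frac{19}{10}$ for large $t$, and the condition $q_+\ge1$ is preserved.

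We always have $q_-=-\langle S_-,v\rangle+o(1)\le1+o(1)$. So if $q_+(t_0)\ge1$, then $2q_+-q_-\ge\frac12$ from time $t_0$ on. By (\ref{eq:bbounds}),
\[ \alpha_+(\gamma(t))\ge\alpha_+(\gamma(t_0))+\tfrac12(t-t_0)-2\qquad\text{for } t\ge t_0 . \]
The remaining claims follow by integrating (\ref{eq:Lipschitz}).
\end{proof}

\begin{Lemma}\label{Lem:regular}
Let $\gamma$ be a ray of type $0$. Then $q_+,q_-\ge\frac9{10}$ for large $t$, and both $\alpha_+(\gamma(t))$ and $\alpha_-(\gamma(t))$ tend to infinity.
\end{Lemma}

\begin{proof}
Now $v^2\pm v$ is nonnegative, so
\begin{equation}\label{eq:riccati}
q_\pm'=2\langle S_\pm,v^2\rangle-2q_\pm^2+o(1)\ge2|q_\pm|(1-|q_\pm|)-o(1) .
\end{equation}
Since $b_\pm\ge0$, we have $q_\pm\ge-\frac1{10}$ at some time, and this condition is preserved. If $q_\pm$ ever reaches $\frac1{10}$, then $q_\pm\ge\frac9{10}$ for large $t$. So each of the two functions is eventually at least $\frac9{10}$ or eventually contained in $[-\frac1{10},\frac1{10}]$.

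By the first inequality in (\ref{eq:bbounds}), the same alternative holds for both. Suppose that it is the second. As $1-v^2$ is a primitive idempotent, (\ref{eq:tenninths}) gives $\langle S_++S_-,v^2\rangle\ge\frac89$. Then for large $t$, by (\ref{eq:riccati}),
\[ (q_++q_-)'\ge\tfrac{16}9-\tfrac4{100}-o(1)>1 . \]
This is impossible, so the first alternative holds. Since $q_\pm\le1+o(1)$, we get $2q_\pm-q_\mp\ge\frac12$ for large $t$. Now use (\ref{eq:bbounds}).
\end{proof}

\subsection{The boundary maps}
\begin{proof}[Proof of Proposition \ref{Prop:boundary}]
\emph{Definition of $f_\pm$.} For $y\in X_\Pi$ with $\alpha_+(y)>6$, let $\gamma_y$ be the flow line of $\partial_{H_+}$ that starts at $y$. Set
\[ f_+(\pr_+y)=(f\circ\gamma_y)(\infty) . \]
Suppose that $y=(x,a)$ and $y'=(x',a')$ have the same image under $\pr_+$. We can join $\gamma_y(t)$ to $\gamma_{y'}(t)$ by first moving $x$ to $x'$ in a fiber of $\pi_+$, and then moving in $\CC$. Since $\alpha_-(H_+)=0$, this path has length at most $C\sinh\alpha_-(a)+C|a-a'|$, independently of $t$. Along its image under $f$, the Lipschitz function $\alpha_+$ tends to infinity uniformly as $t\to\infty$. By (\ref{eq:Lipschitz}) the two limits agree. So $f_+:P_+\to P_+$ is well defined. We define $f_-$ and $(f^{-1})_\pm$ in the same way.

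\emph{Good points.} In a model frame, $\nabla b_+=u(S_+-\frac13)+o(1)$ and $S_+=c_1+O(e^{-2\alpha_+})$. So we can fix $T\ge9$ such that
\begin{equation}\label{eq:gradient}
|\nabla b_+-\tfrac13\partial_{H_+}|<\tfrac1{100}\qquad\text{on }\{\alpha_+>T\}.
\end{equation}
Note also that $|\nabla b_+|\le1$ everywhere. Call $y$ \emph{good} for $f$ if
\[ \alpha_+(y)>T,\qquad\alpha_+(f(y))>T,\qquad\langle\nabla b_+,\nabla(b_+\circ f)\rangle(y)>\tfrac12 . \]
This condition is open, and $y$ is good for $f$ if and only if $f(y)$ is good for $f^{-1}$.

If $y$ is good, then (\ref{eq:gradient}) shows that $q_+(0)\ge1$ for the ray $f\circ\gamma_y$. So by Lemma \ref{Lem:singular},
\begin{equation}\label{eq:good}
\dist\big(f_+(\pr_+y),\pr_+f(y)\big)\le Ce^{-\alpha_+(f(y))} .
\end{equation}
Conversely, Lemma \ref{Lem:singular} and (\ref{eq:gradient}) show that for any $y$ the point $\gamma_y(t)$ is good for large $t$, and that $\alpha_+(f(\gamma_y(t)))\to\infty$.

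\emph{The maps $f_\pm$ are homeomorphisms.} Let $p\in P_+$. There are good points $y$ over $p$ for which the right hand side of (\ref{eq:good}) is arbitrarily small. The estimate holds on a neighborhood of $y$, and $\pr_+$ is open. Hence $f_+$ is continuous at $p$. Likewise $(f^{-1})_+$ is continuous.

Now let $y_t=\gamma_y(t)$ and $p_t=\pr_+f(y_t)$, so that $p_t\to f_+(p)$. Applying (\ref{eq:good}) to $f^{-1}$ at $f(y_t)$ gives
\[ \dist((f^{-1})_+(p_t),p)\le Ce^{-\alpha_+(y_t)}\longrightarrow0 . \]
So $(f^{-1})_+\circ f_+=\id$. By symmetry $f_+$ is a homeomorphism, and so is $f_-$.

\emph{Incidence is preserved.} Let $(p,\ell)\in\Pi$ correspond to $x\in F$ under (\ref{eq:Pi}), and put $y_t=(x,tH_0)$ for $t\ge7$. Then $t\mapsto f(y_t)$ is a ray of type $0$. By Lemma \ref{Lem:regular}, both $\alpha_\pm(f(y_t))$ tend to infinity.

We claim that $y_t$ is good for large $t$. By Lemma \ref{Lem:frames} and (\ref{eq:sign}), there is a Jordan frame $(c'_i)$ such that, in a model frame at $f(y_t)$ and up to $o(1)$, the vectors $df(\partial_{H_0})$ and $df(\partial_{H_+})$ are $c'_1-c'_3$ and $3c'_1-1$. Lemma \ref{Lem:regular} gives
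\[ \langle S_+,c'_1\rangle\ge\langle S_+,c'_1-c'_3\rangle\ge\tfrac9{10}-o(1) . \]
Hence $\partial_{H_+}(b_+\circ f)\ge\frac{17}{10}-o(1)$, and the claim follows from (\ref{eq:gradient}).

By (\ref{eq:good}) we conclude that $\pr_+f(y_t)\to f_+(p)$. In the same way $\pr_-f(y_t)\to f_-(\ell)$. As $\Pi'$ is closed, (\ref{eq:incidence}) shows that $(f_+(p),f_-(\ell))\in\Pi'$. The same argument applies to $f^{-1}$. So $(f_+,f_-)$ maps $\Pi$ onto $\Pi'$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
\subsection{Proof of Theorems \ref{Thm:A} and \ref{Thm:B}}
For $\Pi$ near $F$, Propositions \ref{Prop:approx} and \ref{Prop:Einstein} give a complete Einstein metric $g_\Pi$ on $X_\Pi\cong\IR^{2+3d}$, with $\sup\dev_{g_\Pi}\to0$ as $\Pi\to F$ and with $g_F=\ov g$. This proves (a). Assertion (b) follows from Proposition \ref{Prop:boundary} and the theorem of B\"odi and Kramer.

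Up to isometry there are only finitely many simply connected symmetric spaces of dimension $2+3d$ with $\Ric=\lambda g$, and each is determined by its curvature tensor. So if $\UU$ is small and $g_\Pi$ is locally symmetric, then $g_\Pi$ is isometric to $\ov g=g_F$. The classical plane is self-dual, so (c) follows from (b).

If $\IK=\IR$, then $\Dev_{\hat g}\to0$ at infinity by Proposition \ref{Prop:approx}. By Proposition \ref{Prop:Einstein}, the difference $g_\Pi-\hat g$ and its first two derivatives also tend to zero. Hence $\dev_{g_\Pi}\to0$ at infinity, which proves Theorem \ref{Thm:B}. \qed

\subsection{Proof of the corollaries}
For Corollary \ref{Cor:infdim} we count jets, following Poincar\'e's argument for real hypersurfaces in $\IC^2$. Fix $x_0\in F$. The $k$-jets at $x_0$ of $3d$-dimensional submanifolds of $P_+\times P_-$ through $x_0$ form a manifold $J_k$ of dimension at least
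\[ d\binom{3d+k}{k}-d . \]
By cutting off polynomial graphs over $F$, we see that all jets near that of $F$ are realized by planes in any prescribed neighborhood of $F$.

Suppose that $x_0\in\Pi$ and that $g_\Pi$ is isometric to $g_{\Pi_s}$. By Theorem \ref{Thm:A}(b), $\Pi$ is the preimage of $\Pi_s$, or of its dual, under a pair of diffeomorphisms. The $k$-jet of $\Pi$ at $x_0$ is then a smooth function of $s$ and of the $k$-jets of these two diffeomorphisms. These data range over a manifold of dimension at most
\[ \dim S+4d\binom{2d+k}{k} . \]
For large $k$ this is less than $\dim J_k$. So such jets form a set of measure zero in $J_k$, and any plane whose jet lies outside this set has the required property.

Corollary \ref{Cor:nogap} follows from Theorem \ref{Thm:A} and from Corollary \ref{Cor:infdim}, applied to countable families that contain $F$. \qed

\end{document}
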